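\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The Schr\"odinger equation kicked by spatial white noise: diffusion for all times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

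\begin{abstract}
We prove quantum diffusion, with no scaling limit and no upper bound on the time, for a lattice Schr\"odinger equation in $d\ge3$ that is kicked periodically by a fixed spatial white noise. If the period is large enough, the time-averaged mean square displacement grows linearly, with a positive and finite diffusion constant.
\end{abstract}

\section{Introduction}

We study the long time behavior of the solution of
\begin{equation}\label{e.main}
i\partial_t\psi+\frac12\Delta\psi-V(x)\sum_{m\ge1}\delta(t-m\tau)\psi=0,\qquad \psi(0,\cdot)=\delta_0,\quad x\in\Z^d.
\end{equation}
Here $\Delta$ is the lattice Laplacian and $V$ is a spatial white noise: the variables $V(x)$ are independent and uniform on $[0,2\pi)$. The same $V$ acts at every kick. From now on $t$ counts the kicks, and the meaning of \eqref{e.main} is
\[
\psi_t=U^t\delta_0,\qquad U=e^{-iV}K,\qquad K=e^{i\tau\Delta/2}.
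\]
This is the kicked rotor with random phases, a unitary form of the Anderson model \cite{FGP}. Closely related unitary models are known to be localized when the hopping is weak \cite{HJS}. We are interested in the opposite case, when $\tau$ is large but fixed.

For an autonomous equation with a white noise potential, Gu, Komorowski and Ryzhik \cite{GKR} computed the average wave function at short times in $d=1,2$, without estimating diagrams. Much is now known about the short-distance problem of defining that equation in higher dimensions \cite{HL,GR,DS}. The main long-distance question about waves in a static random medium is whether they diffuse in $d\ge3$. For the Anderson model this is the third problem in Simon's list \cite{Simon}.

The known results on diffusion concern times that are limited in terms of a small parameter. For a potential of size $\lambda$, the kinetic regime $t\sim\lambda^{-2}$ was treated in \cite{Spohn,EY}, and diffusion up to $t\sim\lambda^{-2-\kappa}$ in \cite{ESY,Her,BDH}. For random band matrices of width $W$, see \cite{EK,YYY,DYYY}, one reaches powers of $W$. Diffusion for all times is known when the potential is refreshed in time \cite{KS}, and there is an analogous result for a supersymmetric sigma model \cite{DSZ}. Two recent preprints establish absolutely continuous spectrum for the weakly disordered Anderson model in $d\ge3$, and pure point spectrum in $d=2$ \cite{OA1,OA2}. The spectral type does not determine the rate of spreading, and we do not use these results.

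\subsection*{The main result}

For $T\ge1$, let $\rho=1/T$. The distribution of the particle at a geometric time of mean $T$ is
\[
\pi_T(x)=\sum_{t\ge1}\rho(1-\rho)^{t-1}\,\E|\psi_t(x)|^2 .
\]
If $V$ were resampled at each kick, then $\E|\psi_t|^2$ would be the law of the random walk with transition probabilities $|K_{xy}|^2$. The characteristic function and the variance of its step are
\[
\varphi(k)=\prod_{i=1}^dJ_0\big(2\tau\sin(k_i/2)\big),\qquad D_0=\frac{d\tau^2}{2},
\]
where $J_0$ is the Bessel function.

\begin{theorem}\label{t.main}
Let $d\ge3$. There are $\tau_0$ and $C$, depending only on $d$, such that the following hold for every $\tau\ge\tau_0$.

(i) The limits
\begin{equation}\label{e.D}
D=\lim_{T\to\infty}\frac1T\sum_x|x|^2\pi_T(x)=\lim_{T\to\infty}\frac2{T^2}\sum_{t\le T}\E\sum_x|x|^2|\psi_t(x)|^2
\end{equation}
exist, and $0<(1-C/\sqrt{\log\tau})D_0\le D\le D_0$.

(ii) For all $T\ge\tau$ and all $k$,
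\begin{equation}\label{e.profile}
\Big|\sum_xe^{ik\cdot x}\pi_T(x)-\frac{\varphi(k)}{\varphi(k)+T(1-\varphi(k))}\Big|\le\frac C{\log\tau}.
\end{equation}

(iii) The absolutely continuous part of the spectral measure of $U$ at $\delta_0$ has expected mass at least $1-C/\log\tau$.
\end{theorem}

If $k=\xi/\sqrt T$ and $T\to\infty$, the fraction in \eqref{e.profile} tends to $(1+\tau^2|\xi|^2/4)^{-1}$, the transform of the time-averaged heat kernel. So the bulk of the mass is found at distance of order $\sqrt T$. The existence of $D$ and the upper bound on it come from a monotonicity property that needs no assumption.

\begin{theorem}\label{t.mono}
For all $d\ge1$ and $\tau>0$, the function $T\mapsto T^{-1}\sum_x|x|^2\pi_T(x)$ is non-increasing, and equals $D_0$ at $T=1$.
\end{theorem}

To our knowledge, Theorem \ref{t.main} is the first proof of diffusion as $T\to\infty$ for a quantum particle on $\Z^d$ in a fixed i.i.d.\ medium. It has three limitations. The proof uses that the phases are exactly uniform, and it does not cover the autonomous Anderson model. The statements are averaged over the time and the disorder. Finally, the profile is identified only up to the error in \eqref{e.profile}, which is uniform in $T$ but is not shown to vanish as $T\to\infty$.

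\subsubsection*{The approach by absorbing sites}

The resolvent of $U$ is analytic in the phases $\omega_x=e^{-iV(x)}$. Averaging over $\omega_x$ therefore replaces it by zero, which makes the site $x$ absorbing. This is Lloyd's observation \cite{Lloyd}. We call the absorbing sites terminals. The amplitudes for passing between terminals form a unitary matrix $S$, and we regard $|S_{xy}|^2$ as the conductances of a network, as in B\"uttiker's theory of voltage probes \cite{But}.

Suppose that the phase at one terminal is revealed. The average of $S$ does not change, and the conservation of mass fixes its variance, much as it does in the homogenization argument of \cite{GKR}. As a result, the network changes on average exactly by the classical elimination of a vertex. The fluctuation is small if the entries of $S$ are small. In $d\ge3$ the entries decrease as the terminals are thinned out, because the network is transient. The errors are then summable over all scales.

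Each step fails in rare places, and these have to be controlled, as for random walks in random environments \cite{BK}. Wherever a step fails, we substitute other phases for which it succeeds, and we keep the true phases hidden. At a much later scale, restoring them is a perturbation of low rank, and unitarity makes it harmless.

Theorem \ref{t.mono} is proved in Section \ref{s.taylor}. Section \ref{s.reg} introduces the inductive hypothesis. Sections \ref{s.mart} and \ref{s.thin} contain the thinning step, and Section \ref{s.repair} the repair step. These are iterated in Section \ref{s.iter}, and Theorem \ref{t.main} is deduced in Section \ref{s.end}. Three general probabilistic facts are proved in the appendix.

We write $a\les b$ if $a\le Cb$ with $C$ depending only on $d$. Matrices indexed by a subset of the lattice are extended by zero, and $1_A$ is the projection onto the coordinates in $A$.

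\section{The expansion in the phases and the upper bound}\label{s.taylor}

For complex numbers $|\omega_x|\le1$, let $\Omega=\mathrm{diag}(\omega_x)$ and, when the inverse exists,
\[
\Gamma=K(1-\Omega K)^{-1}=(K^*-\Omega)^{-1}.
\]
This matrix is symmetric. If $\Gamma^\circ$ corresponds to $\omega_a=0$, then
\begin{equation}\label{e.rank1}
\Gamma_{xy}=\Gamma^\circ_{xy}+\frac{\omega_a}{1-\omega_a\Gamma^\circ_{aa}}\,\Gamma^\circ_{xa}\Gamma^\circ_{ay}.
\end{equation}
Using multi-indices, write $(K(\Omega K)^t)_{xy}=\sum_{|\alpha|=t}c_\alpha(x,y)\omega^\alpha$. The monomials in uniform phases are orthonormal, so
\begin{equation}\label{e.pars}
\pi_T(x)=\rho\sum_\alpha|c_\alpha(x,0)|^2(1-\rho)^{|\alpha|}.
\end{equation}

\subsubsection*{Proof of Theorem \ref{t.mono}}

Let $u=1-\rho$, and evaluate $\Gamma$ at $\omega_x=\sqrt u\,e^{-iV(x)}$. Then $\E|\Gamma_{xy}|^2=\sum_\alpha|c_\alpha(x,y)|^2u^{|\alpha|}$. With $\Gamma^\circ$ as in \eqref{e.rank1}, set
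\[
p_a(x)=\frac{|\Gamma^\circ_{xa}|^2}{1-u|\Gamma^\circ_{aa}|^2}.
\]
Averaging over $\omega_a$ gives $\E|\Gamma_{xa}|^2=\E p_a(x)$. The vector $v=\Gamma^\circ\delta_a$ solves $K^*v=\delta_a+\Omega^\circ v$. Hence $\|v\|^2=1+u(\|v\|^2-|v_a|^2)$, which says that $\sum_xp_a(x)=1/\rho$.

Next, expand \eqref{e.rank1} in powers of $\omega_a$. This gives
\[
\sum_\alpha\alpha_a|c_\alpha(x,y)|^2u^{|\alpha|-1}=\E[p_a(x)p_a(y)].
\]
The sum of the left side over $a$ is $\partial_u\E|\Gamma_{xy}|^2$. Let $W(u)=\sum_x|x|^2\E p_0(x)$, which is finite because $\sum_x|x|^2|\psi_t(x)|^2\les\tau^2t^2$. By translation invariance,
\[
W'(u)=\E\sum_{x,y}p_0(x)p_0(y)|x-y|^2=\frac{2W(u)}{1-u}-2\E\Big|\sum_xxp_0(x)\Big|^2 .
\]
Thus $(1-u)^2W(u)=T^{-1}\sum_x|x|^2\pi_T(x)$ is non-increasing in $u$, and $W(0)=D_0$. \qed

\section{Scattering matrices and regular configurations}\label{s.reg}

From now on $d\ge3$, and $\tau$ is large depending on $d$. We work on the torus $\Lambda=(\Z/N\Z)^d$, with the distance given by the maximum norm. The side $N$ is a power of two, and it is taken large after $\tau$ and the number of steps have been fixed.

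A \emph{configuration} is a vector $\omega$ with $|\omega_x|\in\{0,1\}$ for which $\Gamma$ exists. Its \emph{terminals} form the set $A=\{x:\omega_x=0\}$, and its scattering matrix is $S=1_A\Gamma1_A$. If $v$ is supported in $A$ and $w=\Gamma v$, then $K^*w=v+\Omega w$. Taking norms gives $\|1_Aw\|=\|v\|$, so $S$ is a symmetric unitary matrix on $A$. To \emph{close} a set $C\subset A$ is to give its points phases of modulus one. This replaces $\Gamma$ by
\begin{equation}\label{e.close}
\Gamma'=\Gamma+\Gamma G\Gamma,\qquad G=(\Omega_C^{-1}-S_{CC})^{-1}.
\end{equation}

We put $P_{xy}=|S_{xy}|^2$ and, for real $f$,
\[
\cE_S(f)=\frac12\sum_{x,y}P_{xy}(f_x-f_y)^2=\la f,(1-P)f\ra .
\]
For $A'\subset A$ and a function $f$ on $A'$, we let $\cE_S^{A'}(f)$ be the minimum of $\cE_S$ over all extensions of $f$ to $A$. The form $\cC_A=\cE_K^A$ is the classical prediction for $\cE_S$.

\subsubsection*{The classical energy}

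\begin{lemma}\label{l.free}
We have $|K_{xy}|\les\tau^{-1}$, $|K_{xy}|\le e^{C\tau-|x-y|}$ and $\sum_y|K_{xy}|^2|x-y|^2\les\tau^2$. For a function $F$ on $\Lambda$ with mean $\bar F$,
\begin{align}
\|F(\cdot+z)-F\|_2^2&\les(1+|z|^2/\tau^2)\,\cE_K(F),\label{e.shift}\\
\|F-\bar F\|_{10}^2&\les\cE_K(F).\label{e.sob}
\end{align}
If the points of $A$ are at mutual distances at least $b\ge1$, then
\begin{equation}\label{e.cap}
\cC_A(p)\ge(1-C\tau^{-1/10})\|p\|_2^2-C\big((\tau b)^{-1/10}+|A|^{-1}\big)\|p\|_1^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first three bounds follow from $|J_m(\tau)|\les\tau^{-1/3}$, from the exponential series, and from the value of $D_0$. The symbol of $|K_{xy}|^2$ on $\Lambda$ differs from $\varphi$ by an amount exponentially small in $N$, and we keep the same notation for it. Standard bounds on $J_0$ give
\[
1-|\varphi(k)|\gtrsim\min(1,\tau^2|k|^2),\qquad|\varphi(k)|\les(\tau|k|)^{-1/2},\qquad|\nabla\varphi|\les\tau .
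\]
The first of these implies \eqref{e.shift}. It also shows that $(1-\varphi)^{-5/4}$ has a bounded average over $k\ne0$. Then \eqref{e.sob} follows from the Hausdorff--Young and H\"older inequalities.

Let $h$ be the kernel with symbol $a=\varphi/(1-\varphi)$, where $a(0)=0$. Averaging $|a|$ gives $|h|\les\tau^{-1/2}$. For $|x|\ge C\tau$, choose a dual vector $k'$ with $|k'|\les1/|x|$ and $|e^{ik'\cdot x}-1|\ge1$. Then $|h(x)|$ is at most the average of $|a(k+k')-a(k)|$. We split this average at $|k|=u=(\tau/|x|)^{1/5}$, and use $|a|\les|k|^{-2}$ and $|\nabla a|\les\tau|k|^{-4}$. This gives $|h(x)|\les u+\tau|x|^{-1}u^{-4}\les u$. The geometric mean of the two bounds yields
\[
|h(x)|\les(\tau(1+|x|))^{-1/10}\quad\text{for all }x.
\]
Let $g$ be $p$ minus its mean over $A$, extended by zero. For any extension $F$ of $p$,
\[
\cE_K(F)\ge2\la g,F\ra-\la g,(1+h)g\ra=\|g\|_2^2-\la g,hg\ra .
\]
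Since $\|g\|_1\le2\|p\|_1$ and $\|g\|_2^2\ge\|p\|_2^2-\|p\|_1^2/|A|$, we obtain \eqref{e.cap}.
\end{proof}

For a power of two $\ell\ge\tau$, we partition $\Lambda$ into cubes $B$ of side $\ell$, called blocks. We denote by $B^*$ and $B^+$ the sets of points within distance $\ell$ and $2\ell$ of $B$.

\begin{lemma}\label{l.glue}
(i) For every $F$ there are constants $c_B$ with $\sum_B\|F-c_B\|^2_{\ell^{10}(B^*)}\les\cE_K(F)$.

(ii) Let $\cD$ be a symmetric bilinear form with $\cD(1,\cdot)=0$, whose matrix has range at most $\ell/4$. Suppose that $|\cD(u,v)|^2\le\epsilon^2\cE_K(u)\cE_K(v)$ whenever $u$ and $v$ are supported in the same $B^*$. Then $|\cD(F,F)|\les\epsilon\,\cE_K(F)$ for all $F$.
\end{lemma}

\begin{proof}
Let $m_B$ be the mean of $F$ on $B^*$. By \eqref{e.shift},
\begin{equation}\label{e.poin}
\sum_B\sum_{x\in B^*}(F_x-m_B)^2\les(\ell/\tau)^2\cE_K(F).
\end{equation}
Let $\eta_B$ be any $C/\ell$-Lipschitz functions with values in $[0,1]$, supported in $B^*$. The Leibniz rule and \eqref{e.poin} give
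\begin{equation}\label{e.cut}
\sum_B\cE_K(\eta_B(F-m_B))\les\cE_K(F).
\end{equation}
The same argument works with $B^+$ in place of $B^*$. Taking then $\eta_B=1$ on $B^*$ and using \eqref{e.sob}, we get (i).

For (ii), take a $C/\ell$-Lipschitz partition of unity $\chi_B$, with $\chi_B$ supported within $\ell/4$ of $B$. Take $\eta_B$ supported in $B^*$ and equal to one within $\ell/2$ of $B$. Put $H=\sum_Bm_B\chi_B$ and $g_B=\eta_B(H-m_B)$. Since $\cD$ has short range and vanishes on constants,
\[
\cD(F,F)-\cD(H,H)=\sum_B\cD\big(\eta_B(F-m_B)+g_B,\ \chi_B(F-m_B)\big),
\]
\[
\cD(H,H)=-\frac12\sum_B\sum_{x,y}\chi_B(x)\cD_{xy}(H_x-H_y)^2=\sum_B\Big[\cD(\chi_Bg_B,g_B)-\frac12\cD(\chi_B,g_B^2)\Big].
\]
Let $o_B$ be the maximum of $|m_B-m_{B'}|$ over the blocks $B'\subset B^+$. By \eqref{e.poin}, we have $\sum_Bo_B^2\tau^2\ell^{d-2}\les\cE_K(F)$. The function $g_B$ is bounded by $Co_B$ and is $Co_B/\ell$-Lipschitz. A $\lambda$-Lipschitz function supported in $B^*$ has energy $\les\lambda^2\tau^2\ell^d$. These facts, \eqref{e.cut} and the hypothesis bound both sums by $C\epsilon\,\cE_K(F)$.
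\end{proof}

We measure the decay of matrices by
\[
\|W\|_{(\ell)}=\max_y\sum_xe^{|x-y|/\ell}|W_{xy}|.
\]
This norm is submultiplicative, and it dominates the operator norm of a symmetric matrix. By \eqref{e.shift},
\begin{equation}\label{e.tail}
\sum_{x,y}|W_{xy}|(F_x-F_y)^2\les\ell^{d+2}\|W\|_{(\ell)}\,\cE_K(F).
\end{equation}

\subsubsection*{The inductive hypothesis}

Let $\gamma=2000$, $j_0=\lfloor\log\tau/(40\gamma)\rfloor$ and $\delta=4/j_0$. For $j\ge j_0$, put
\[
n_j=j^{100},\qquad\nu_j=e^{3j},\qquad R_j=2^{j^3},\qquad b_j=e^{30\gamma(j-j_0)},\qquad\epsilon_j=\sum_{j_0\le i<j}i^{-2}.
\]
We write $n$ and $\nu$ for $n_j$ and $\nu_j$. Let $e^{-\gamma j}\le\theta\le e^{-j}$. Since $j_0$ is large, fixed powers of $n$ and $\log R_j$ are much smaller than fixed positive powers of $\nu$ and $1/\theta$. These in turn are much smaller than $2^{j^2}$. A configuration is \emph{$(j,\theta)$-regular} if it has the following properties.
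\begin{itemize}
\item[(R1)] The terminals are at mutual distances at least $b_j$, and every site is within distance $R_j$ of a terminal.
\item[(R2)] $\|\Gamma\|_{(R_j)}\le e^{\nu}$.
\item[(R3)] $P_{xy}\le\theta$ for $x\ne y$, and $\sum_{y\ne x}P_{xy}^2\le I:=n^{12}\theta^2$ for all $x\in A$.
\item[(R4)] $e^{-\epsilon_j}\cC_A\le\cE_S\le e^{\epsilon_j}\cC_A$.
\end{itemize}
By Lemma \ref{l.free}, the configuration $\omega=0$ is $(j_0,e^{-\gamma j_0})$-regular.

Note that $(\tau b_j)^{-1/10}\le e^{-\gamma j_0}\theta^3$, and that $|A|\to\infty$ as $N\to\infty$, by (R1). So \eqref{e.cap} and (R4) give
\begin{equation}\label{e.small}
\la p,Pp\ra\le\delta\|p\|_2^2+\theta^3\|p\|_1^2,\qquad\text{and in particular}\quad P_{xx}\le2\delta .
\end{equation}
The same holds for any symmetric unitary $S'$ on a subset $A'\subset A$, provided that $|A'|\ge\theta^{-4}$ and $\cE_{S'}\ge(1-3/j_0)\cC_{A'}$.

The next four sections are devoted to the following statement.

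\begin{proposition}\label{p.main}
Let $0<\rho\le1/\tau$. There are $j$ and $\theta$ such that, for all large $N$, one can construct on one probability space:
\begin{itemize}
\item independent uniform phases $\omega_x$, $x\in\Lambda$;
\item a set $M$, independent of $\omega$, that contains each site independently with probability $\rho$;
\item an almost surely $(j,\theta)$-regular configuration $\tilde\omega$,
\end{itemize}
in such a way that $\tilde\omega$ and $\omega1_{\Lambda\setminus M}$ differ on a set of expected size at most $\delta\rho|\Lambda|$.
\end{proposition}

\section{Closing the terminals one at a time}\label{s.mart}

By \eqref{e.rank1}, closing a terminal $a$ with a uniform phase replaces $S$ by
\begin{equation}\label{e.one}
S^+_{xy}=S_{xy}+\zeta S_{xa}S_{ay},\qquad\zeta=\frac{\omega_a}{1-\omega_aS_{aa}} .
\end{equation}
We have $\E\zeta=0$ and $\E|\zeta|^2=1/m_a$, where $m_a=1-P_{aa}$. Therefore $\E P^+_{xy}=P_{xy}+P_{xa}P_{ay}/m_a$. This is the star--mesh transformation, so
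\begin{equation}\label{e.star}
\E\,\cE_{S^+}(f)=\min_{f_a}\cE_S(f)=\cE_S(f)-\frac{\cE_S(f,\delta_a)^2}{m_a}.
\end{equation}
We now iterate this identity. Put $\kappa=e^{-\gamma}/5$.

\begin{proposition}\label{p.mart}
In a $(j,\theta)$-regular configuration, close a set $C\subset A$, $|C|\le e^{n/2}$, with independent uniform phases. With probability at least $1-4e^{-n^2/2}$, the new scattering matrix $S'$ satisfies
\begin{align}
|S'_{xy}-S_{xy}|&\le\sqrt{\kappa\theta},&&x\ne y\in A\setminus C,\label{e.m1}\\
\sum_{y\notin C\cup\{x\}}(P'_{xy})^2&\le\sum_{y\notin C\cup\{x\}}P_{xy}^2+2\kappa^2I,&&x\in A\setminus C,\label{e.m2}\\
|\cE_{S'}-\cE_S^{A\setminus C}|&\le\theta^{1/20}\,\cE_S^{A\setminus C}.\label{e.m3}
\end{align}
\end{proposition}

\subsubsection*{Proof of Proposition \ref{p.mart}}

We close the points of $C$ in a uniformly random order. After $i$ steps, let $C_i$ be the part of $C$ that is still open, $A_i$ the set of all terminals, and $S(i)$ the scattering matrix. We write $\E_i$ for the conditional expectation given these steps. Put $s_i=1/|C_i|$, so that $\sum_is_i\le n$. Define the weights
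\[
w_0=\kappa^2,\qquad w_{i+1}=\min\{n^2,(1+s_i/2)w_i\}.
\]
If $w_{i+1}<n^2$, then $s_i/w_i\le3(1/w_i-1/w_{i+1})$. Otherwise $w_i\ge n^2/2$. Hence $\sum_is_i/w_i\les1$. For $x\in A_i$, let
\[
\Phi_x(i)=\sum_{y\in A\setminus C,\,y\ne x}P_{xy}(i)^2+w_i\sum_{y\in C_i,\,y\ne x}P_{xy}(i)^2 .
\]
Finally, let $\cD_i=\cE_{S(i)}-\cE_S^{A_i}$. We stop at the first step at which one of the bounds
\begin{equation}\label{e.stop}
|S_{xy}(i)-S_{xy}|\le\sqrt{\kappa\theta},\qquad\Phi_x(i)\le\Phi_x(0)+\kappa^2I,\qquad|\cD_i|\le\theta^{1/20}\cE_S^{A_i}
\end{equation}
fails, where $x\ne y$ range over $A_i$. If we never stop, then \eqref{e.m1}--\eqref{e.m3} hold.

Before we stop, the off-diagonal entries of $P(i)$ are at most $4\theta$, and their squares have row sums $\les I$. Also \eqref{e.small} holds for $P(i)$, and so $|\zeta|\le2$. We will apply Lemma \ref{l.matrix} to four stopped martingales, and show that \eqref{e.stop} cannot fail unless one of them exceeds the bound in that lemma. Below, matrix entries refer to step $i$, and $a$ is the terminal that is closed next. Quantities attached to a closed terminal are frozen.

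\emph{The entries.} The increment $\zeta S_{xa}S_{ay}$ of $S_{xy}$ has mean zero and is bounded by $8\theta$. Its variance is at most $4s_i\sum_{a\ne x,y}P_{xa}P_{ay}\les s_iI$, and the sum of its squared modulus over $(x,y)$ is at most $4$. We apply Lemma \ref{l.matrix} with $v=n\sqrt I$ to the two diagonal matrices, indexed by the pairs $(x,y)$, formed by the real and the imaginary parts. This suffices, because $2n^2v=2n^9\theta\le\sqrt{\kappa\theta}$.

\emph{The rows.} Fix $x$. Let $p$ and $p^\circ$ be the restrictions of the row $P_{x\cdot}$ to $C_i\setminus\{x\}$ and to $A\setminus(C\cup\{x\})$. We first raise the weight to $w_{i+1}$. This adds to $\Phi_x$ a predictable amount, at most $s_iw_i\|p\|_2^2/2$. Let $W_y\in\{1,w_{i+1}\}$ be the new weight of $y$. Put $g_y=W_yP_{xy}\overline{S_{xy}}$ for $y\ne x$, and $g_x=0$. Closing $a\ne x$ then changes $\Phi_x$ by
\begin{equation}\label{e.dPhi}
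-w_{i+1}P_{xa}^2+4\Re\big[\zeta S_{xa}\big((S(i)g)_a-S_{aa}g_a\big)\big]+O\Big(\sum_{y\ne x,a}W_y\big(P_{xy}P_{xa}P_{ay}+P_{xa}^2P_{ay}^2\big)\Big).
\end{equation}
The middle term has mean zero. Averaging over $a$, we get
\[
\E_i\Phi_x(i+1)-\Phi_x(i)\le s_i\Big(-\frac{w_i}2\|p\|_2^2+C\la p^\circ,Pp\ra+Cw_i\la p,Pp\ra+Cn^2I^2\Big).
\]
We apply \eqref{e.small} to $w_i^{1/2}p+w_i^{-1/2}p^\circ$. All entries are non-negative, so
\[
\la p^\circ,Pp\ra+w_i\la p,Pp\ra\le\delta\big(w_i\|p\|_2^2+2I/w_i\big)+Cn^2\theta^3 .
\]
Since $\delta$ is small, the drift is at most $Cs_i(\delta I/w_i+n^2\theta^3)$. These bounds sum to at most $\kappa^2I/2$.

It remains to bound the fluctuations. We have $\|g\|_2^2\les n^4\theta I$, and the last term of \eqref{e.dPhi} is $\les n^2IP_{xa}$. By the unitarity of $S(i)$, the sum over $a$ of the squares of \eqref{e.dPhi} is $\les n^4\theta^2I=I^2/n^8$, whatever the phases are. Also \eqref{e.dPhi} is $\les|S_{xa}|$, so the sum of its squares over $x$ is $\les1$. Hence Lemma \ref{l.matrix} applies, with $v=I/n^3$, to the diagonal matrix of the martingale parts of the $\Phi_x$. This suffices, because $n^2v\le\kappa^2I/2$.

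\emph{The energy.} Let $\mathcal H$ be the space of real functions on $A$ modulo constants, with $\|f\|^2=\cE_S(f)$ given by the initial matrix $S$. A form on $A_i$ that vanishes on constants defines, by restriction of functions, a symmetric operator on $\mathcal H$. Let $\cX_i$ be $\cE_{S(i+1)}$ minus its average over $\omega_a$, and let $\cY_i(f)=\cD_i(f,\delta_a)^2/m_a$.

Suppose that $f$ minimizes $\cE_S$ given its values on $A_m$. For $i<m$ we then have $\cE_S^{A_i}(f)=\|f\|^2$ and $\cE_S^{A_i}(f,\delta_a)=0$. So \eqref{e.star} gives
\begin{equation}\label{e.sum}
\cD_m(f)=\sum_{i<m}\big(\cX_i(f)-\cY_i(f)\big).
\end{equation}
Since $\cE_S^{A_i}(g)\le2\|g\|_2^2$, the last bound in \eqref{e.stop} implies $\sum_a\cD_i(f,\delta_a)^2\le2\theta^{1/10}\|f\|^2$ for every $f$. Thus $\cY_i\ge0$ has rank at most one, $\|\cY_i\|\les\theta^{1/10}$, and $\|\E_i\cY_i\|\les s_i\theta^{1/10}$.

For any $f$, $g$ and any constant $c$, we have $\cX_i(f,g)=\sum_{x\ne a}k_x(g_x-c)$, with
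\[
k_x=\sum_{y\ne a}\Big(2\Re\big[\zeta\overline{S_{xy}}S_{xa}S_{ay}\big]+(|\zeta|^2-m_a^{-1})P_{xa}P_{ay}\Big)(f_x-f_y).
\]
Let $u_y=S_{ya}(f_a-f_y)$ and $e_a(f)=\|u\|_2^2$. The rows $x$ and $a$ of $S(i)$ are orthogonal, so
\[
\sum_{y\in A_i}\overline{S_{xy}}S_{ay}(f_x-f_y)=(S(i)^*u)_x .
\]
It follows that
\[
|k_x|\les|S_{xa}|\Big(|(S(i)^*u)_x|+|u_x|+|S_{xa}|\sqrt{e_a(f)}\Big).
\]
The $\ell^2$ norm of the bracket is at most $3\sqrt{e_a(f)}$. By \eqref{e.sob} and (R4), we can choose $c$ with $\|g-c\|_{10}\les\|g\|$. H\"older's inequality then gives $\sum_{x\ne a}P_{xa}(g_x-c)^2\les\theta^{1/5}\|g\|^2$. Therefore
\[
\|\cX_if\|^2\les\theta^{1/5}e_a(f).
\]
Now $\sum_ae_a(f)=2\cE_{S(i)}(f)\les\|f\|^2$. Hence $\|\cX_i\|\les\theta^{1/10}$ and $\|\E_i\cX_i^2\|\les s_i\theta^{1/5}$. By \eqref{e.sob}, the functionals $f\mapsto f_y-f_a$ have bounded norms on $\mathcal H$. Summing $e_a(f)$ over an orthonormal basis thus gives $\tr\cX_i^2\les1$.

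We apply Lemma \ref{l.matrix} with $v=C\theta^{1/10}$ to $\cX_i-\cY_i+\E_i\cY_i$. By \eqref{e.sum}, we obtain $|\cD_m|\les n^2\theta^{1/10}\cE_S^{A_m}$, which is stronger than the last bound in \eqref{e.stop}. \qed

\section{The thinning step}\label{s.thin}

Fix a $(j,\theta)$-regular configuration, and set
\[
r=\nu^2R_j,\qquad\ell=R_{j+1}.
\]
In this section and the next, we write $W\approx W'$ if $\|W-W'\|_{(\ell)}\le e^{-c\nu^2}$, where $c>0$ is a constant that may decrease from line to line. We call errors of this size \emph{negligible}. The relation $\approx$ is preserved under multiplication by matrices of norm $e^{C\nu}$. By (R2), $\Gamma$ has range $r$ up to a negligible error.

Two distinct terminals are \emph{in conflict} if $P_{xy}\ge\kappa\theta$ or $|x-y|<b_{j+2}$. By (R1)--(R3), a terminal is in conflict with fewer than $n^{13}$ others, all within distance $r$. Given $q\in[n^{-30},n^{-15}]$, we mark each terminal independently with probability $q$. The \emph{survivors} are the marked terminals that are not in conflict with a marked terminal. They form a set $A'$, and
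\begin{equation}\label{e.surv}
\Pb(x\in A')\ge q(1-n^{-2}).
\end{equation}
We close $C=A\setminus A'$ with independent uniform phases.

\begin{proposition}\label{p.thin}
There are events $\cA_B$, indexed by the blocks of side $\ell$, with the following properties. The event $\cA_B$ depends only on the marks and the new phases within distance $3\ell$ of $B$, and $\Pb(\cA_B^c)\le e^{-n^{3/2}}$. If all $\cA_B$ occur, then the new configuration is $(j+1,e^{-\gamma}\theta)$-regular, and its terminals are $b_{j+2}$-separated.
\end{proposition}

\subsubsection*{The local events}

Let $C_B=C\cap B^+$. Let $G_B$ be the matrix $G$ in \eqref{e.close}, and $S^B$ the scattering matrix, that we obtain by closing only $C_B$. The event $\cA_B$ is defined by three conditions.
\begin{itemize}
\item[(a)] For $x\in A\cap B$, the sums over $y\in A'$ with $0<|y-x|\le r$ satisfy $\sum P_{xy}\ge q/4$ and $\sum P_{xy}^2\le I/n$.
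\item[(b)] The matrix $S^B$ satisfies \eqref{e.m1}--\eqref{e.m3}, with $C_B$ in place of $C$.
\item[(c)] $\|G_B\|\le e^\nu$, and $|G_B(x,y)|\le e^{-\nu^2/4}$ if $|x-y|\ge\ell/100$.
\end{itemize}
The sums in (a) have means at least $q/2$ and at most $qI$, respectively. We use the bounded differences inequality with respect to the marks. For the first sum, the squared differences add up to $\les n^{26}I$. We bound the second sum by the sum over all marked $y$, for which they add up to at most $\theta^2I=I^2/n^{12}$. Each bound in (a) thus fails with probability at most $e^{-n^2}$. Union bounds over $B^+$ are harmless, since $\log\ell\les j^3$. Condition (b) is covered by Proposition \ref{p.mart}.

For (c), restrict $S$ to $A\cap B^+$, delete its entries with $|x-y|>r$, and divide by $1+e^{-\nu^2/2}$. The result $W$ is a contraction. Fix $x,y\in A\cap B^+$ with $|x-y|\ge\ell/100$. Consider
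\[
F(\omega)=\big(W(1-\Omega W)^{-1}\big)_{xy}=\sum_\alpha c_\alpha\omega^\alpha,\qquad\text{with }\omega_x=\omega_y=0 .
\]
The computation that proved the unitarity of $S$ shows that $|F|\le1$ in the polydisc. Let $\beta=n^{-60}$. Suppose that each variable is, independently, a uniform phase with probability $e^{-\beta}$ and zero otherwise. Parseval's identity then gives
\[
\sum_\alpha|c_\alpha|^2e^{-\beta|\supp\alpha|}\le1 .
\]
Since $W$ has range $r$, a coefficient $c_\alpha$ vanishes unless $|\supp\alpha|\ge\ell/(100r)-1\ge\nu^4$.

Any set $Z$ of terminals contains $|Z|/n^{27}$ points whose survival depends on disjoint sets of marks. Hence $\Pb(Z\cap A'=\emptyset)\le e^{-2\beta|Z|}$. If we evaluate $F$ at the new phases on $C_B\setminus\{x,y\}$, and at zero elsewhere, we therefore get
\[
\E|F|^2=\sum_\alpha|c_\alpha|^2\,\Pb(\supp\alpha\cap A'=\emptyset)\le e^{-\beta\nu^4}\le e^{-\nu^3}.
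\]
Let $\tilde G=(\Omega^{-1}_{C_B}-W_{C_BC_B})^{-1}$. By Lemma \ref{l.frac}, $\|\tilde G\|\le e^\nu/2$ outside an event of probability $e^{-\nu/3}$. If $x,y\in C_B$, the $\{x,y\}$ block of $\tilde G$ is the inverse of a $2\times2$ Schur complement with off-diagonal entry $-F$. Thus $|\tilde G_{xy}|\le|F|\,\|\tilde G\|^2$. The resolvent identity gives $\|G_B-\tilde G\|\les e^{2\nu-\nu^2/2}$. By Markov's inequality for $|F|^2$, condition (c) fails with probability at most $e^{-\nu/4}$. This proves the bound on $\Pb(\cA_B^c)$.

\subsubsection*{Proof of Proposition \ref{p.thin}}

Assume that all $\cA_B$ occur. The survivors are $b_{j+2}$-separated by definition, and by (a) every old terminal is within $r$ of one of them. This gives (R1).

Let $H=\Omega_C^{-1}-S_{CC}$, and let $B'$ be the set of points within $3\ell/2$ of $B$. We have $HG_B=1_{C_B}-1_{C\setminus B^+}SG_B$. By (c), this gives $HG_B1_{B'}\approx1_{C\cap B'}$. Our norm is a maximum over columns, so $H\sum_BG_B1_B\approx1_C$. It follows that $G=H^{-1}$ exists, and that
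\[
\|G\|_{(\ell)}\le e^{2\nu},\qquad G1_{B'}\approx G_B1_{B'} .
\]
By \eqref{e.close}, $\|\Gamma'\|_{(\ell)}\le e^{5\nu}$, which gives (R2). Moreover,
\begin{equation}\label{e.loc}
S'1_{B^*}\approx S^B1_{B^*},\qquad\text{and $S'$ has range $\ell/50$ up to a negligible error.}
\end{equation}
Distinct survivors satisfy $P_{xy}<\kappa\theta$. So (a), (b) and \eqref{e.loc} give, up to negligible errors, $P'_{xy}\le4\kappa\theta$ and $\sum_{y\ne x}(P'_{xy})^2\le I/n+2\kappa^2I$. This is (R3) with $e^{-\gamma}\theta$ in place of $\theta$.

The form $\cE_S^{A'}$ has conductances $\bar P=1_{A'}(P+P(1-P_{CC})^{-1}P)1_{A'}$. By (a), and since $r/\ell\ll q$, we have $\|P_{CC}\|_{(\ell)}\le1-q/5$. The terms of order greater than $\nu^3$ in the Neumann series for $(1-P_{CC})^{-1}$ are therefore negligible, and $\nu^3r\le\ell/100$. The same is true with $C_B$ in place of $C$. Thus \eqref{e.loc} also holds for the conductances of $\cE_S^{A'}$ and $\cE_S^{A\setminus C_B}$.

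Let $\cD$ be the form $\cE_{S'}-\cE_S^{A'}$, with the edges longer than $\ell/50$ removed. By \eqref{e.tail}, the removed part is negligible relative to $\cE_K$. If $u$ is supported in $B^*$, then $\|u\|_2^2\les\ell^2\cE_K(u)$ by \eqref{e.shift}, and $\cE_S^{A\setminus C_B}(u)\le2\cE_K(u)$ by (R4). Hence \eqref{e.m3} and \eqref{e.loc} show that $\cD$ satisfies the hypothesis of Lemma \ref{l.glue}(ii) with $\epsilon=C\theta^{1/20}$. We apply that lemma to the $\cE_K$-minimizing extension of a function $f$ on $A'$, and get
\[
|\cE_{S'}(f)-\cE_S^{A'}(f)|\les\theta^{1/20}\,\cC_{A'}(f).
\]
Taking minima in (R4) gives $e^{-\epsilon_j}\cC_{A'}\le\cE_S^{A'}\le e^{\epsilon_j}\cC_{A'}$. Since $\theta^{1/20}\ll j^{-2}$, we obtain (R4) at level $j+1$. \qed

\section{The repair step}\label{s.repair}

We now show that the phases on small isolated sets can be changed almost arbitrarily, if we also close a few well chosen terminals. Let $L=2^{j^2}R_j$.

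\begin{proposition}\label{p.repair}
Consider a $(j,\theta)$-regular configuration with $\theta\le e^{-\gamma j/2}$ and $b_{j+1}$-separated terminals. Let $Q_i\subset\Lambda\setminus A$ be non-empty sets at mutual distances at least $L$, with $|Q_i|\le\nu$ and $\operatorname{diam}Q_i\le2nL$. Then there exist:
\begin{itemize}
\item sets $X_i\subset A$ within distance $L/8$ of $Q_i$, with $|X_i|\le\theta^{-1/9}$;
\item sets $\cG_i$ of phase vectors on $Z_i=Q_i\cup X_i$, of uniform measure at least $1-e^{-2\nu}$,
\end{itemize}
with the following property. If the configuration is overwritten on every $Z_i$ by an element of $\cG_i$, then it becomes $(j+1,\theta^{1/11})$-regular.
\end{proposition}

\subsubsection*{The choice of the terminals}

Note that $\nu\le\theta^{-1/300}$. Fix $Q=Q_i$, and let $\Psi=\Gamma_{AQ}$, so that $\|\Psi\|\le e^\nu$. For $X\subset A$, let $\Psi_X$ be $\Psi$ followed by the orthogonal projection onto the complement of $\ell^2(X)+S\ell^2(X)$ in $\ell^2(A)$. Denote the rows of $\Psi_X$ by $\phi_x$, and put
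\[
H_X=\Psi_X^*\Psi_X+e^{-12\nu},\qquad\lambda_x=\phi_xH_X^{-1}\phi_x^* .
\]
Then $\sum_x\lambda_x\le|Q|\le\nu$, and $\lambda_x=0$ on $X$.

We start from $X=\emptyset$. As long as some $x$ has $\lambda_x>\theta^{1/10}$, we add one such point to $X$. The number of steps is bounded by a determinant argument familiar from row sampling \cite{CMP}. Adding $x$ puts $\delta_x$ in the subspace that is projected out, so $H_{X\cup\{x\}}\le H_X-\phi_x^*\phi_x$. Thus
\[
\det H_{X\cup\{x\}}\le(1-\lambda_x)\det H_X .
\]
The determinant stays between $e^{-12\nu|Q|}$ and $e^{3\nu|Q|}$. The procedure therefore ends with
\[
|X|\le15\nu^2\theta^{-1/10}\le\theta^{-1/9}.
\]
At all stages, $\|S_{XX}\|\le\sqrt{2\delta}+|X|\sqrt\theta\le1/2$. Consequently,
\begin{equation}\label{e.SX}
\|\xi\|\le2\|1_{A\setminus X}S\xi\|\qquad\text{for }\xi\in\ell^2(X).
\end{equation}
In particular, for a unit vector $u$ we have $\Psi_Xu=\Psi u-S\xi$ outside $X$, with $\xi\in\ell^2(X)$ and $\|\xi\|\le2e^\nu$. By (R2), $\lambda_x$ is negligible when $x$ is farther than $r$ from $Q\cup X$. So the final set $X$ lies within distance $|X|r\le L/8$ of $Q$.

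\subsubsection*{A single repair}

Overwrite the configuration on $Z=Q\cup X$ only, and let $\Xi$ be the change in $\Omega$. The new matrix is
\[
\Gamma^Z=\Gamma+\Gamma\Theta\Gamma,\qquad\Theta=\Xi(1-\Gamma_{ZZ}\Xi)^{-1}=\Xi+\Xi\Gamma^Z\Xi .
\]
We let $\cG$ be the set of phases for which $\Theta$ exists and $\|\Theta\|\le e^{5\nu}$. For the new phases we have $\Omega\Gamma^Z=(1-\Omega K)^{-1}-1$. So Lemma \ref{l.frac} shows that the complement of $\cG$ has measure at most $e^{-2\nu}$.

Assume that the phases are in $\cG$, and let $J$ be the restriction of $\Gamma\Theta\Gamma$ to $A\setminus X$. It is a difference of two contractions, so $\|J\|\le2$. For a unit vector $v$, we have $Jv=1_{A\setminus X}(\Psi u+S\xi_0)$, with $\|u\|\le e^{6\nu}$ and $\xi_0\in\ell^2(X)$. By the definition of $\Psi_X$, we can rewrite this as
\[
Jv=\Psi_Xu+1_{A\setminus X}S\xi,\qquad\xi\in\ell^2(X).
\]
The two terms are orthogonal, so each has norm at most $2$. It follows that $|(\Psi_Xu)_x|^2\le\lambda_x\la u,H_Xu\ra\le5\lambda_x$, and that $\|\xi\|\le4$ by \eqref{e.SX}. Taking the supremum over $v$, we find
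\begin{equation}\label{e.J}
\sum_y|J_{xy}|^2\les p_x:=\lambda_x+\sum_{a\in X}P_{xa},\qquad x\in A\setminus X .
\end{equation}
These weights satisfy
\begin{equation}\label{e.p}
\|p\|_\infty\les\theta^{1/10},\qquad\|p\|_{5/4}\le\theta^{1/50}\nu^{4/5}+|X|\theta^{1/5}\les\theta^{1/60}.
\end{equation}

\subsubsection*{Proof of Proposition \ref{p.repair}}

We now overwrite all the $Z_i$. Let $\Theta_0=\bigoplus_i\Theta_i$, and let $\Gamma_1$ consist of the entries of $\Gamma$ between different sets $Z_i$. Then $\Gamma_1\approx0$. Also $\|\Theta_0\|_{(\ell)}\le e^{6\nu}$, because $\operatorname{diam}Z_i\le\ell$. Hence the new matrix exists, and
\[
\Gamma'=\Gamma+\Gamma\Theta_0(1-\Gamma_1\Theta_0)^{-1}\Gamma\approx\Gamma+\Gamma\Theta_0\Gamma .
\]
Thus $\|\Gamma'\|_{(\ell)}\le e^{9\nu}$, which gives (R2).

Let $A'=A\setminus\bigcup_iX_i$. The $L/4$-neighborhoods $N_i$ of the sets $Q_i$ are disjoint, and
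\begin{equation}\label{e.SJ}
S'\approx1_{A'}S1_{A'}+\sum_i1_{N_i}J_i1_{N_i}.
\end{equation}
By \eqref{e.J} and \eqref{e.p}, we have $P'_{xy}\les\theta^{1/10}$ for $x\ne y$, and $\sum_{y\ne x}(P'_{xy})^2\les\theta^{1/5}$. This gives (R3). For $a\in X_i$, we have $\sum_{y\in X_i}P_{ay}\le1/2$, so there is a point of $A'$ within $r$ of $a$. This gives (R1).

For (R4), let $f$ be a function on $A'$, and $F$ its $\cE_K$-minimizing extension. We use Lemma \ref{l.glue}(i) with blocks of side between $3nL$ and $6nL$. Each $N_i$ lies in some $B^*$, and each $B^*$ contains $\les n^d$ of these sets. Let $c_i$ be the constant of the block chosen for $N_i$, and $p^i$ the weights \eqref{e.J} for $Q_i$. By \eqref{e.p} and H\"older's inequality,
\begin{equation}\label{e.hardy}
\sum_i\sum_{x\in N_i\cap A'}p^i_x(f_x-c_i)^2\les n^d\theta^{1/60}\,\cC_{A'}(f).
\end{equation}
Put $\cE^\circ(f)=\frac12\sum_{x,y\in A'}P_{xy}(f_x-f_y)^2$. We compare both $\cE_{S'}$ and $\cE_S^{A'}$ with this form.

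First, $\sqrt{2\cE_{S'}(f)}$ is the Hilbert--Schmidt norm of the commutator $[f,S']$. We insert \eqref{e.SJ}, and replace $f$ by $f-c_i$ in the $i$th term. By \eqref{e.J}, \eqref{e.hardy} and \eqref{e.tail},
\[
\big|\sqrt{\cE_{S'}(f)}-\sqrt{\cE^\circ(f)}\big|^2\les n^d\theta^{1/60}\,\cC_{A'}(f).
\]
Second, let $\tilde F$ equal $c_i$ on $X_i$, and $F$ elsewhere. Then $\cE^\circ(f)\le\cE_S^{A'}(f)\le\cE_S(\tilde F)$. In $\cE_S(\tilde F)-\cE^\circ(f)$, the edges from $X_i$ to $N_i$ are controlled by \eqref{e.hardy}. The other edges are negligible by \eqref{e.tail}, because Lemma \ref{l.glue}(i) gives $\cE_K(\tilde F)\les\theta^{-1}\cE_K(F)$.

Altogether, $|\cE_{S'}-\cE_S^{A'}|\les n^d\theta^{1/120}\cC_{A'}$, and (R4) follows as in the thinning step. \qed

\section{The iteration}\label{s.iter}

In this section we prove Proposition \ref{p.main}. Let $t_k=j_0^{4^k}$ for $k\ge0$. We start from $\tilde\omega=0$ and perform steps $j=j_0,j_0+1,\ldots$. The steps $t_2,t_3,\ldots$ are repair steps, and all the others are thinning steps.

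The parameter $\theta$ starts at $e^{-\gamma j_0}$. It is multiplied by $e^{-\gamma}$ in a thinning step, and raised to the power $1/11$ in a repair step. Hence $e^{-\gamma j}\le\theta\le e^{-j}$ always, and $\theta\le e^{-\gamma j/2}$ before each repair. Each repair follows a thinning step, so the terminals have the required separation.

We stop after finitely many steps, and choose $q_j\in[n_j^{-30},n_j^{-15}]$ so that $\prod_jq_j=\rho$. This is possible: from the second step on, the intervals covered by the successive products overlap, and their union contains $(0,1/\tau]$.

The \emph{true data} are a uniform phase $\omega_x$ for each site, and a Bernoulli$(q_j)$ mark for each site and each thinning step, all independent. Let $M_j$ be the set of sites with a true mark at every thinning step before step $j$. Its density $\rho_j$ is at least $e^{-j^2}$. The set $M$ is the last of the $M_j$.

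\subsubsection*{The coupling}

We generate the true data gradually, and keep track of their conditional law. Suppose that a group of true variables is conditionally independent of the others and has the law $\mu$. Let $\cG$ be a set with $\mu(\cG)\ge1-e^{-n}$. Then
\begin{equation}\label{e.split}
\mu=(1-e^{-n})\,\mu(\,\cdot\mid\cG)+e^{-n}\mu',
\end{equation}
where $\mu'$ is a probability measure and $\mu'\le e^n\mu$.

A \emph{draw} is the following operation. We sample a \emph{virtual} value from $\mu(\,\cdot\mid\cG)$, and toss an independent coin that fails with probability $e^{-n}$. If the coin succeeds, the true value is set equal to the virtual one. If it fails, the true value stays hidden, and its conditional law becomes $\mu'$. By \eqref{e.split}, the conditional law of the true data is a martingale. If we sample whatever is left at the end, the true data therefore have the required product law. We index the coins by the step, the kind of draw (marks or phases) and the first site of the group.

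The configuration $\tilde\omega$ is built from virtual values only. The set of sites of a failed draw of phases is called a \emph{defect}. We maintain the following conditional law for the true phases. On the terminals they are independent and uniform. On different defects they are independent of each other and of the rest. Elsewhere they are equal to $\tilde\omega$.

\emph{A thinning step.} We first draw the marks of the terminals, block by block. The sets $\cG$ are supplied by Lemma \ref{l.beck}, applied to the events
\[
\big\{\Pb(\cA_B^c\mid\text{marks})\le e^{-n^{5/4}}\big\}.
\]
These fail with probability at most $e^{-n^{5/4}}$, by Markov's inequality. The remaining true marks of this step play no further role in the construction, and we sample them at once. We then draw the phases on the sets $C\cap B$, applying Lemma \ref{l.beck} to the events $\cA_B$ with the virtual marks fixed. All $\cA_B$ hold for the virtual values, so Proposition \ref{p.thin} applies.

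\emph{A repair step.} For $k\ge1$, let \emph{generation $k$} consist of all the defects present after step $t_k$. A \emph{$k$-block} is a block of side $R_{t_k+1}$. It is \emph{occupied} if it meets a defect of generation $k$.

At step $j=t_{k+1}$, we link two occupied $k$-blocks if their distance is at most $L$. For each connected component with at most $n$ blocks, we let $Q_i$ be the union of its defects of generation $k$. All other defects are left alone. A defect created at step $j'$ has diameter at most $R_{j'+1}$, so each defect of generation $k$ belongs to a single component. We have $\operatorname{diam}Q_i\le2nL$ and $\log|Q_i|\les t_k^3=j^{3/4}$, so Proposition \ref{p.repair} applies.

Each site takes part in at most one draw of phases per step. Hence the conditional law of the true phases on $Z_i$ has density at most $e^{jn|Q_i|}\le e^\nu$ with respect to the uniform law. It thus gives $\cG_i$ probability at least $1-e^{-\nu}\ge1-e^{-n}$. We draw the phases on each $Z_i$, and overwrite $\tilde\omega$ with the virtual values. If the coin succeeds, the defects in $Q_i$ disappear. If it fails, they are replaced by the single defect $Z_i$.

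By construction, $\tilde\omega$ is regular after every step.

\subsubsection*{The defects are rare}

We claim that, for any $m$ distinct $k$-blocks,
\begin{equation}\label{e.peierls}
\Pb(\text{all of them are occupied})\le\exp(-mt_k^{20}).
\end{equation}
Among these blocks, select $m'\ge m/5^d$ whose neighborhoods $B^*$ are disjoint. A $k$-block $B$ can be occupied for two reasons.

The first is the failure of a coin that belongs to a step in $[t_{k-1},t_k]$ and to a site in $B^*$. This has probability at most $\exp(Ct_k^3-t_k^{25})\le\exp(-t_k^{24})$, independently for the selected blocks.

The second, possible only for $k\ge2$, is that $B$ meets a component that was too large to be repaired at step $t_k$. Then $B^*$ contains $n_{t_k}$ occupied $(k-1)$-blocks. There are at most $\exp(Ct_{k-1}^{12})$ blocks of that size in $B^*$. By \eqref{e.peierls} for $k-1$, the probability that the second reason applies to $m''$ given selected blocks is at most
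\[
\exp\big(m''n_{t_k}(Ct_{k-1}^{12}-t_{k-1}^{20})\big)\le\exp(-m''t_k^{24}).
\]
One of the two reasons applies to at least half of the selected blocks. So the left side of \eqref{e.peierls} is at most $2^{m'+1}\exp(-m't_k^{24}/2)$, and the claim follows by induction.

Consider a site that is in a defect before step $j\in(t_k,t_{k+1}]$. Either it is in generation $k$, or the coin of its block has failed in a later thinning step. For $j\le t_1$ only the second case occurs. Therefore
\begin{equation}\label{e.rare}
\Pb(x\text{ is in a defect before step }j)\le e^{-j^4}.
\end{equation}

\subsubsection*{Proof of Proposition \ref{p.main}}

Let $A_j$ be the set of terminals of $\tilde\omega$ before step $j$. A virtual mark is present with conditional probability at most $q_j/(1-e^{-n_j})$. Hence
\[
\E|A_j|\le\rho_j|\Lambda|\prod_{i\ge j_0}(1-e^{-n_i})^{-1}.
\]
Let $a_j=\E|A_j\cap M_j|/(\rho_j|\Lambda|)$, so that $a_{j_0}=1$ and $a_j\le1$. In a thinning step, a point of $A_j\cap M_j$ stays in both sets if the true marks make it a survivor and the mark coins of the $3^d$ nearest blocks succeed. By \eqref{e.surv}, this has conditional probability at least $q_j(1-1/n_j)$. A repair step removes at most $\theta^{-1/9}e^{-j^4}|\Lambda|\le\rho_j|\Lambda|/n_j$ terminals on average, by \eqref{e.rare}. In both cases $a_{j+1}\ge a_j-1/n_j$.

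It follows that, at the end, $\E|A\triangle M|\les j_0^{-99}\rho|\Lambda|$. The vectors $\tilde\omega$ and $\omega1_{\Lambda\setminus M}$ agree outside $A\triangle M$ and the defects. Together with \eqref{e.rare}, this completes the proof. \qed

\section{Proof of the main result}\label{s.end}

Fix $T\ge\tau$, and apply Proposition \ref{p.main} with $\rho=1/T$. Let $S^M$ be the scattering matrix of $\omega1_{\Lambda\setminus M}$, which exists almost surely. Let $S$ and $A$ belong to $\tilde\omega$, and let $E$ be the number of sites at which the two configurations differ. We will compare $\pi_T$ with the probability distribution
\[
\pi^M(x)=\E\big[\,|S^M_{x0}|^2\ \big|\ 0\in M\big].
\]

\subsubsection*{The flux between the terminals}

The matrix $S^M-S$ has rank at most $3E$ and norm at most $2$, so its trace norm is $\les E$. Comparing the diagonals and using \eqref{e.small}, we get
\begin{equation}\label{e.return}
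\pi^M(0)\les\delta .
\end{equation}
Let $f_x=e^{ik\cdot x}$, with $k$ dual to $\Lambda$. We define its energy as the sum of the energies of its real and imaginary parts. Then $\cE_S(f)=|A|-\tr(S^*\bar fSf)$, and so $|\cE_{S^M}(f)-\cE_S(f)|\les E$. By (R4), $|\cE_S(f)-\cC_A(f)|\les\delta|A|$. The minimizing extensions of $f$ are bounded by one, so adding a point to $A$ changes $\cC_A(f)$ by at most $4$. Hence $|\cC_A(f)-\cC_M(f)|\les E$.

We take expectations and divide by $\rho|\Lambda|$. This gives
\begin{equation}\label{e.walk}
\sum_xe^{ik\cdot x}\pi^M(x)=\E\big[e^{ik\cdot Y_\sigma}\ \big|\ 0\in M\big]+O(\delta).
\end{equation}
Here $Y$ is the random walk from the origin with transition probabilities $|K_{xy}|^2$, and $\sigma\ge1$ is the time of its first return to $M$. The law of $Y_\sigma$ is bounded below by
\[
\sum_{t\ge1}\rho(1-\rho)^{t-1}\,\Pb\big(Y_t=x,\ Y_s\notin\{0,x\}\text{ for }0<s<t\big).
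\]
Dropping the condition on $Y_s$ adds a total mass of at most $2\sum_{s\ge1}(1-\rho)^s\Pb(Y_s=0)$. For large $N$ this is $\les\tau^{-1/2}$, by the bounds on $\varphi$. Thus the right side of \eqref{e.walk} equals
\[
\sum_{t\ge1}\rho(1-\rho)^{t-1}\varphi(k)^t+O(\delta)=\frac{\varphi(k)}{\varphi(k)+T(1-\varphi(k))}+O(\delta).
\]

\subsubsection*{From terminals to time}

With the coefficients of Section \ref{s.taylor}, taken on $\Lambda$, Parseval's identity gives
\[
\E\big[\,|S^M_{x0}|^2\ \big|\ 0,x\in M\big]=\sum_{\alpha_0=\alpha_x=0}|c_\alpha(x,0)|^2(1-\rho)^{|\supp\alpha|}.
\]
Since $|\supp\alpha|\le|\alpha|$, both $\pi^M(x)$ and $\pi_T(x)$ are bounded below by the part $\pi^\circ(x)$ of the sum \eqref{e.pars} in which $\alpha_0=\alpha_x=0$.

We show that $\pi^\circ$ has almost full mass. Let $\Omega^\circ$ have uniform phases, except for a zero at the origin, and let $\chi_t=K(\Omega^\circ K)^t\delta_0$. The case $x=0$ above and \eqref{e.return} give
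\begin{equation}\label{e.first}
\sum_{t\ge0}(1-\rho)^t\,\E|\chi_t(0)|^2\les\delta .
\end{equation}
We also have $\|\chi_t\|^2=1-\sum_{s<t}|\chi_s(0)|^2$. So the terms of \eqref{e.pars} with $\alpha_0=0$, summed over $x$, have the total mass
\[
\sum_{t\ge0}\rho(1-\rho)^t\,\E\|\chi_t\|^2\ge1-C\delta .
\]
By symmetry and translation invariance, the terms with $\alpha_x=0$ have the same total mass. Hence $\sum_x\pi^\circ(x)\ge1-C\delta$, and $\|\pi_T-\pi^M\|_1\les\delta$.

\subsection*{Proof of Theorem \ref{t.main}}

We have proved \eqref{e.profile} on the torus, since $\delta\les1/\log\tau$. For fixed $t$, the quantities $\E|\psi_t(x)|^2$ and $\E|\chi_t(0)|^2$ converge as $N\to\infty$ to their counterparts on $\Z^d$, because $K$ decays exponentially. This gives (ii), and also \eqref{e.first} on $\Z^d$.

The first limit in \eqref{e.D} exists and is at most $D_0$, by Theorem \ref{t.mono}. The second is equal to it, by Karamata's Tauberian theorem. For the lower bound, we use \eqref{e.profile} with $k=2\tau^{-1}\sqrt{a/T}\,e_1$, where $a>0$, and the inequality $1-\cos s\le s^2/2$. Letting $T\to\infty$, and using the symmetry between the coordinates, we obtain
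\[
\frac a{1+a}-C\delta\le a\,\frac D{D_0}.
\]
The choice $a=\sqrt\delta$ proves (i).

For (iii), we use the generating function of the first return amplitudes, as in \cite{GVWW}. Let $g(z)=\sum_{t\ge0}\chi_t(0)z^t$. This function is bounded by one in the unit disc and does not depend on $\omega_0$. Letting $\rho\to0$ in \eqref{e.first} gives $\E\int|g|^2\les\delta$, where the integral is over the unit circle with its normalized measure. By \eqref{e.rank1},
\[
\la\delta_0,(1-zU)^{-1}\delta_0\ra=\frac1{1-z\omega_0g(z)} .
\]
The absolutely continuous part of the spectral measure therefore has the mass
\[
\int\frac{1-|g(z)|^2}{|1-z\omega_0g(z)|^2}.
\]
Wherever $|g|<1$, the average of the integrand over $\omega_0$ equals one. So the expected mass is at least $1-\E\int|g|^2\ge1-C\delta$. \qed

\appendix

\section{Three probabilistic tools}

The first tool is a matrix martingale inequality in the style of Ahlswede and Winter \cite{AW}. As in \cite{Min}, a trace takes the place of the dimension.

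\begin{lemma}\label{l.matrix}
Let $X_i$, $0\le i<m\le e^n$, be Hermitian martingale differences, and let $s_i\ge0$ be deterministic with $\sum_is_i\le n$. Suppose that
\[
\|X_i\|\le v,\qquad\|\E_iX_i^2\|\le s_iv^2,\qquad\tr\E_iX_i^2\le e^nv^2 .
\]
If $n\ge10$, then all partial sums have norm at most $n^2v$, with probability at least $1-e^{-n^2/2}$.
\end{lemma}

\begin{proof}
We may take $v=1$. Let $Y_i$ be the partial sums, stopped when the norm first exceeds $n^2$, and let $Z_i=\tr(e^{Y_i}+e^{-Y_i}-2)$. By the Golden--Thompson inequality and the bound $e^{\pm X_i}\le1\pm X_i+X_i^2$,
\[
\E_iZ_{i+1}\le Z_i+\tr\big[(e^{Y_i}+e^{-Y_i})\E_iX_i^2\big]\le(1+s_i)Z_i+2e^n .
\]
Thus $\E Z_m\le2e^{3n}$. If we have stopped, then $Z_m\ge e^{n^2}-2$.
\end{proof}

The second is the basic a priori bound of the fractional moment method \cite{AM,HJS}.

\begin{lemma}\label{l.frac}
Let $W$ be a contraction, and let $\Omega$ be diagonal with entries of modulus at most one, such that $1-\Omega W$ is invertible. Replace the entries of $\Omega$ on a set $Z$ by independent uniform phases. Then $1-\Omega W$ is almost surely invertible, and
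\[
\Pb\big(\|1_Z(1-\Omega W)^{-1}1_Z\|>s\big)\les|Z|^2s^{-1/2}.
\]
\end{lemma}

\begin{proof}
Multiply the new phases by a common number $z$ with $|z|<1$. If $\Omega Wu=u$, then a comparison of norms shows that $Wu$ vanishes on $Z$. So $u$ solves the same equation for the original $\Omega$, and $u=0$. The determinant is thus a non-zero polynomial in $z$, without roots in the open disc.

For $v$ supported in $Z$, the function $g(z)=\la v,(1-\Omega W)^{-1}v\ra$ is analytic in the disc, with $\Re g\ge0$ and $g(0)=\|v\|^2$. Since $|g|^{1/2}\le\sqrt2\Re g^{1/2}$, the mean of $|g|^{1/2}$ on the unit circle is at most $\sqrt2\|v\|$. The law of the phases is invariant under a common rotation. By polarization, each entry of $1_Z(1-\Omega W)^{-1}1_Z$ has a bounded moment of order $1/2$, and we conclude by Markov's inequality.
\end{proof}

The third is a simple form of the method of conditional probabilities for the local lemma, see \cite{Beck}.

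\begin{lemma}\label{l.beck}
Consider finitely many independent variables, taken in a fixed order, and finitely many events. Suppose that each event depends on at most $m$ variables, and that each variable affects at most $m$ events. Suppose also that each event fails with probability less than $(e^{-n}/m)^m$. Then to each variable one can assign a set $\cG$ of probability at least $1-e^{-n}$, dep�ending on the previous variables, such that all the events occur if every variable falls in its set.
\end{lemma}

\begin{proof}
Let $\cG$ consist of the values that multiply the conditional probability of each failure by at most $me^n$. By Markov's inequality, it has probability at least $1-e^{-n}$. If all the variables fall in their sets, then the final conditional probability of each failure is less than one, and so it is zero.
\end{proof}

\end{document}
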